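# The Full λ-Calculus is Reasonable for Time and Space under Every Strategy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forster, Kunze and Roth showed that the number of β-steps and the size of the largest term are reasonable measures of time and space for weak call-by-value evaluation. We remove the restriction on the evaluation order. Our main result is a deterministic algorithm that computes the normal form of an untyped λ-term in time polynomial in the sizes of the term and its normal form and in the length of a *shortest* β-reduction between them. The algorithm is not given this reduction. It follows that the two natural measures are reasonable for every strategy of the full λ-calculus, computable or not. If the strategy can select its redex in polynomial time and linear space, a single Turing machine achieves polynomial overhead in time and constant factor overhead in space.

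The proof accelerates the interaction abstract machine. A reduction of length $k$ forces the trace of this machine, which can be exponentially long, to have a grammar of size $O(k^2)$ in which every nonterminal is generic in $O(k)$ parts of the state. We show that a square-free trace of this kind can be reconstructed in polynomial time without knowing the grammar.

## 1 Introduction

The invariance thesis of Slot and van Emde Boas [SvEB84] calls a model of computation *reasonable* if it and Turing machines simulate each other with polynomial overhead in time and constant factor overhead in space. The liberal reading of the thesis allows separate simulations for the two resources, while the orthodox reading asks for one simulation that meets both bounds [vEB90]. For the λ-calculus, the obvious candidates are the following measures.

**Definition 1.** Let $R$ be a β-reduction $s=s_0\to s_1\to\dots\to s_k$ ending in a normal form. We put $\mathrm{Time}(R)=k$ and $\mathrm{Space}(R)=\max_i|s_i|$. We write $\mathrm{Time}(s)$ and $\mathrm{Space}(s)$ for the minima of these quantities over all such reductions of $s$.

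Forster, Kunze and Roth [FKR20] proved the orthodox thesis for decision problems under weak call-by-value evaluation, and left the full λ-calculus open. For time alone, positive answers are known for several strategies. They include head reduction [AD12], leftmost-outermost reduction [AD16], strong call-by-value [ACS21] and strong call-by-need [BCD26]. Each of these results fixes a strategy and implements it with sharing, in such a way that only subterms of the input are copied. This *subterm property* has been regarded as the essential ingredient of reasonable cost models [Acc23, ADV24]. To our knowledge, no polynomial simulation was known for arbitrary reductions.

### Result and Discussion

We prove that every reduction bounds the cost of normalisation, in whatever order it contracts its redexes.

**Theorem 2.** *There is a Turing machine that, given a closed term $s$ with normal form $t$, computes $t$ in time polynomial in $|s|$, $|t|$ and $\mathrm{Time}(s)$.*

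A *strategy* selects a redex in every term that has one. It is *tractable* if a Turing machine computes the selection in polynomial time and linear space. The leftmost and rightmost versions of outermost and innermost reduction are tractable. So is weak call-by-value, if it is continued by leftmost-outermost reduction where it would otherwise stop.

Fix an alphabet $\Sigma$ with at least two letters, and let $\ulcorner x\urcorner$ be the Scott encoding of $x\in\Sigma^*$. A function $f:\Sigma^*\to\Sigma^*$ is *λ-computable in time $\mathcal T$ and space $\mathcal S$* if there is a closed term $s_f$ such that every $s_f\ulcorner x\urcorner$ has a reduction $R$ to $\ulcorner f(x)\urcorner$ with $\mathrm{Time}(R)\le\mathcal T(|x|)$ and $\mathrm{Space}(R)\le \mathcal S(|x|)$. The space of a Turing machine counts all its tapes.

**Theorem 3.** *Let $f:\Sigma^*\to\Sigma^*$ and $\mathcal T,\mathcal S\in\Omega(n)$.*

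1. *If $f$ is λ-computable in time $\mathcal T$ and space $\mathcal S$, then some Turing machine computes $f(x)$ in time $\mathrm{poly}(\mathcal T(|x|)+|f(x)|)$, and some Turing machine computes it in space $O(\mathcal S(|x|))$.*
2. *If, moreover, the reductions follow a tractable strategy, then one Turing machine meets both bounds.*
3. *If a Turing machine computes $f$ in time $\mathcal T$ and space $\mathcal S$, then there is a closed term $s_f$ such that **every** maximal reduction of $s_f\ulcorner x\urcorner$ ends in $\ulcorner f(x)\urcorner$, with time $O(\mathcal T(|x|))$ and space $O(\mathcal S(|x|))$.*

For decision problems $|f(x)|$ is constant. Thus the liberal thesis holds for all strategies, and the orthodox thesis holds for all tractable ones. The main theorem of [FKR20] is the case of weak call-by-value. We do not treat sublinear space, and we do not know whether tractability can be dropped from part 2.

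Two examples show why Theorem 2 does not follow from the known simulations. Let $I=\lambda x.x$ and $\overline2=\lambda fx.f(fx)$, and write $\overline 2^{\,n}(u)$ for $\overline2(\overline2(\cdots(\overline 2\,u)))$ with $n$ copies of $\overline2$.

- Innermost reduction normalises $\overline2^{\,n}(I)$ in $3n$ steps, whereas leftmost-outermost reduction needs at least $2^n$. So we cannot standardise the reduction and apply [AD16].
- Innermost reduction also normalises $\overline2^{\,n}(\lambda x.\,y\,x\,x)$ in $3n$ steps. The result has depth at least $2^n$ and size at least $2^{2^n}$. Such a term can occur in the middle of a reduction to a Boolean, and sharing of subterms cannot represent it in polynomial space.

Nor can we simply follow a shortest reduction, since no computable strategy always finds one [Bar84, Section 13.5].

### Simulation Strategies

Our simulation performs no β-steps. It starts from the interaction abstract machine, which moves a token through the fixed input term and stores its data in a tree. We call the sequence of transitions the *trace*.

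Suppose that the input reduces to a Boolean in $k$ steps. Undoing one step replaces each transition by a bounded number of transitions. It also enlarges the visited part of the term by at most three nodes, however large the term is. Hence the trace has a grammar of size $O(k^2)$. Each nonterminal comes with a pattern that fixes the state in which it starts, except for $O(k)$ subtrees that are moved but never read. We call this a *certificate*. In addition, the trace contains no factor of the form $ww$. Section 3 proves these facts.

The certificate is used only in the analysis. The algorithm of Section 4 predicts the rest of the trace from the part it has seen, as a Lempel–Ziv parser would. It executes each exponentially long prediction in polynomial time by adapting earlier executions of the same words. Square-freeness ensures that a word occurs in only a few essentially different situations, and that only a few predictions fail.

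For the space bound we interleave this algorithm with naive reduction, following the idea of [FKR20]. Section 5 gives the converse simulation, and Section 6 assembles Theorem 3.

## 2 Preliminaries

We write $w[i,j)$ for the factor of a word $w$ at positions $i,\dots,j-1$. A word is *square-free* if it has no factor $uu$ with $u$ nonempty. In a square-free word, distinct occurrences of the same factor never overlap.

### 2.1 The λ-Calculus

We use untyped terms, and $\to$ contracts any β-redex. As in [FKR20], size refers to unary de Bruijn indices: $|n|=1+n$, $|\lambda s|=1+|s|$ and $|st|=1+|s|+|t|$. On tapes, terms are written in prefix notation. We display them with names, and put $\mathsf{true}=\lambda xy.x$ and $\mathsf{false}=\lambda xy.y$. For $\Sigma=\{a_1,\dots,a_m\}$, the Scott encoding is
$$\ulcorner\varepsilon\urcorner=\lambda x_1\dots x_m e.\,e,\qquad \ulcorner a_jw\urcorner=\lambda x_1\dots x_me.\,x_j\ulcorner w\urcorner .$$

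### 2.2 Tree Machines

A *pattern* is a finite tree over a ranked alphabet and variables in which no variable occurs twice. A *state* is a pattern without variables. Nodes are identified by *addresses*, which are words of child indices, and $\le$ is the prefix order on addresses. We write $p|_\alpha$ for the subtree at $\alpha$ and $p[\alpha\leftarrow q]$ for its replacement by $q$. A *hole* of $p$ is the address of a variable. A pattern $p\theta$ obtained by substitution is an *instance* of $p$. Every hole of an instance of $p$ extends a hole of $p$.

A *rule* $\rho$ is a pair $\ell_\rho\to r_\rho$ of patterns with the same variables. Rules apply only at the root: $p\cdot\rho=r_\rho\theta$ if $p=\ell_\rho\theta$, and $p\cdot\rho$ is undefined otherwise. We extend this to words of rules, read from left to right. If $p\cdot w$ is defined, then $(p\theta)\cdot w=(p\cdot w)\theta$.

A *tree machine* $M$ consists of an initial state $\sigma_0$ and a finite set of rules, at most one of which applies to any state. Its *trace* $W$ is the sequence of rules applied in its run, and $\sigma_i=\sigma_0\cdot W[0,i)$. By determinism, $\sigma_i\cdot w$ is defined exactly if $w$ occurs in $W$ at position $i$.

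A rule $\rho$ induces a partial map $[\rho]$ on addresses. If a variable has address $\pi$ in $\ell_\rho$ and $\pi'$ in $r_\rho$, then $[\rho](\pi\gamma)=\pi'\gamma$ for all $\gamma$. For a word $w$, let $[w]$ be the composite of the maps of its letters, applied from left to right. A *port* of $w$ is a $\le$-minimal element of $\operatorname{dom}[w]$.

**Lemma 4.**

1. *If $\alpha\in\operatorname{dom}[w]$, then $[w](\alpha\gamma)=[w](\alpha)\gamma$ for all $\gamma$, and exactly one prefix of $\alpha$ is a port.*
2. *If $p\cdot w$ is defined and $\alpha$ is a hole of $p$, then $[w](\alpha)$ is defined and is a hole of $p\cdot w$.*
3. *If $\sigma\cdot w$ is defined and $\alpha\in\operatorname{dom}[w]$ is an address of the state $\sigma$, then $\sigma[\alpha\leftarrow\tau]\cdot w=(\sigma\cdot w)\big[[w](\alpha)\leftarrow\tau\big]$ for every state $\tau$.*

*Proof.* For a single rule, the claims hold because each variable occurs exactly once on each side. Induction on $|w|$ gives the rest. ∎

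### 2.3 Compressed Words and Trees

A *composition system* is a list of definitions $X:=a$, $X:=YZ$ or $X:=Y[i,j)$. Here $a$ is a letter, $Y$ and $Z$ are defined earlier, and $i,j$ are written in binary. We write $\mathrm{val}(X)$ for the word defined by $X$. A *straight-line program* (SLP) uses only the first two forms. A system with $m$ definitions defines words of length at most $2^m$, so its bit size is polynomial in $m$ and the size of the letters.

**Fact 5.** *A composition system can be converted in polynomial time into an SLP for the same word ([Hag00]; see [Sch06, Theorem 7.1]). Given SLPs for $u$ and $w$, one can decide in polynomial time whether $u$ occurs in $w$, and find the first occurrence [Lif07].*

By binary search, longest common prefixes and lexicographic comparisons of compressed words are then also computable in polynomial time. We store a state as a compressed word, using the code
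$$\mathrm{code}(f(\tau_1,\dots,\tau_m))=f\ [_1\ \mathrm{code}(\tau_1)\ ]\ \cdots\ [_m\ \mathrm{code}(\tau_m)\ ].$$

**Lemma 6.** *For compressed states and addresses, the following can be done in polynomial time.*

1. *Given $\sigma\ne\tau$, compute an address at which both have a node and the symbols differ.*
2. *Given $\sigma$ and $\alpha$, find the interval of $\mathrm{code}(\sigma)$ occupied by $\mathrm{code}(\sigma|_\alpha)$, or report that there is no node at $\alpha$.*

*Proof.* The address of a node is the list of indices of the brackets that are open at its position. To compute it, take an SLP for the prefix up to that position. For each nonterminal $X$, compute the number $c_X$ of unmatched closing brackets and the word $o_X$ of indices of unmatched opening brackets. For $X:=YZ$ and $e=\min(|o_Y|,c_Z)$, we have $c_X=c_Y+c_Z-e$, and $o_X$ is $o_Y$ without its last $e$ letters, followed by $o_Z$. These equations give a composition system for the address.

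For part 1, take the first position at which the codes differ. It holds node symbols, because the brackets are determined by the preceding symbols.

For part 2, note that nodes appear in lexicographic order of their addresses. The position of the $j$-th node is found by counting the node symbols under each nonterminal. Binary search on $j$ finds the first and the last node whose address extends $\alpha$. After the last one, the code of the subtree continues with as many closing brackets as these two addresses differ in length. ∎

In particular, $\sigma[\alpha\leftarrow\tau|_{\alpha'}]$ can be added to a composition system with $O(1)$ new definitions, and $\sigma\cdot\rho$ with $O(|\ell_\rho|+|r_\rho|)$. The addresses serve only to compute intervals and do not enter that system.

## 3 The Abstract Machine

We use the interaction abstract machine [Gir89, Mac95, DR99] in the presentation of [ADV20], written as a tree machine.

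### 3.1 Rules

Let $t$ be a closed term. An application node $n$ has children $n0$, the function, and $n1$, the argument. An abstraction node $n$ has the child $n0$. The *level* $\mathrm{lev}(n)$ is the number of argument edges on the path from the root to $n$. For a variable occurrence $y$ with binder $n$, put $\mathrm{ar}(y)=\mathrm{lev}(y)-\mathrm{lev}(n)$.

The alphabet of the machine $M(t)$ has three kinds of symbols:

- *control symbols* ${\downarrow}n$ and ${\uparrow}n$ of rank $\mathrm{lev}(n)+1$, for each node $n$;
- a symbol $y$ of rank $\mathrm{ar}(y)$, for each variable occurrence $y$;
- symbols $\epsilon$, $\bullet$ and $::$ of ranks $0$, $1$ and $2$.

In the rules below, $z$ and $T$ are variables, and $L$ and $B$ are lists of variables whose lengths are determined by the ranks.
$$\begin{array}{lrcll}
\mathsf{app}_n:&{\downarrow}n(L,T)&\to&{\downarrow}n0(L,\bullet T)&n\text{ an application}\\
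\mathsf{arg}_n:&{\uparrow}n0(L,z::T)&\to&{\downarrow}n1(z,L,T)&n\text{ an application}\\
\mathsf{lam}_n:&{\downarrow}n(L,\bullet T)&\to&{\downarrow}n0(L,T)&n\text{ an abstraction}\\
\mathsf{var}_y:&{\downarrow}y(B,L,T)&\to&{\uparrow}n(L,y(B)::T)&n\text{ the binder of }y
\end{array}$$
The machine also has the *mirror* $\overline\rho$ of each of these rules, obtained by exchanging the two sides and exchanging $\downarrow$ with $\uparrow$. In each case, $n$ is the *site* of the rule and of its mirror. The control symbols on the left and on the right of a rule are its *source* and *target*.

The initial state is ${\downarrow}\mathrm{root}(\bullet\bullet\bullet\,\epsilon)$, and $W(t)$ denotes the trace. The size of $M(t)$ is polynomial in $|t|$. Inspection of the eight kinds of rules gives the following.

**Lemma 7.**

1. *At most one rule applies to any state, and no rule has source ${\uparrow}\mathrm{root}$.*
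2. *A rule with target ${\downarrow}m$ or source ${\uparrow}m$ has the parent of $m$ as its site. A rule with source ${\downarrow}m$ or target ${\uparrow}m$ has site $m$, or the binder of $m$ if $m$ is a variable.*
3. *A rule whose site $n$ is an abstraction has ${\downarrow}n$ or ${\uparrow}n$ as source or target. A rule whose site $n$ is an application has ${\downarrow}n0$ or ${\uparrow}n0$ as source or target.*

A *test* is a closed term $\lambda z.s$ such that $s$ reduces to $\mathsf{true}$ or $\mathsf{false}$. The outer abstraction keeps the root out of every redex. By confluence, reducts of tests are tests.

### 3.2 Undoing a β-Step

Let $t$ be a test, and let $t\to t'$ contract the redex $(\lambda x.u)v$ at node $a$. Put $b=a0$, $c=b0$ and $d=a1$, so that $c$ and $d$ are the roots of $u$ and $v$.

For each occurrence $o$ of $x$, the term $t'$ contains a copy of $v$. We write its nodes as $(o,n)$, where $n$ is a node of $v$. The other nodes of $t'$ are the nodes of $t$ outside $v$, except for $a$, $b$ and the occurrences of $x$. So each node $n'$ of $t'$ has an *origin* $\mathrm{or}(n')$ in $t$. Each rule $\rho'$ of $M(t')$ likewise has an origin $\mathrm{or}(\rho')$, the rule of the same kind whose index is the origin of the index of $\rho'$. The site of $\mathrm{or}(\rho')$ is never $a$ or $b$.

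**Translating patterns.** Let $h$ be the tree homomorphism from patterns of $M(t')$ to patterns of $M(t)$ given by
$$\begin{array}{rcll}
{\updownarrow}(o,n)(E,B,L,T)&\mapsto&{\updownarrow}n(E,o(B),L,T),\\
(o,y)(E,B,L_1)&\mapsto&y(E,o(B),L_1)&\text{if $y$ is bound outside $v$.}
\end{array}$$
Here $\updownarrow$ stands for either arrow. We have $|B|=\mathrm{ar}(o)$, and $|E|$ is the level of $n$, respectively $y$, minus $\mathrm{lev}(d)$. Every other symbol that names a node is replaced by the symbol naming its origin, which has the same rank. The symbols $\epsilon$, $\bullet$ and $::$ and the variables are unchanged.

The map $h$ neither copies nor deletes variables, and it commutes with substitution. It therefore preserves the number of holes and the instance relation.

**Translating rules.** Call a node $n'$ of $t'$ a *joint* if it is the root of the contractum or the root $(o,d)$ of a copy. Define
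$$\mathrm{in}(n')=\begin{cases}
\mathsf{app}_a\,\mathsf{lam}_b&\text{if $n'$ is only the root of the contractum,}\\
\mathsf{var}_o\,\mathsf{arg}_a&\text{if $n'$ is only the root $(o,d)$ of a copy,}\\
\mathsf{app}_a\,\mathsf{lam}_b\,\mathsf{var}_o\,\mathsf{arg}_a&\text{if $n'$ is both (that is, $u=x$),}\\
\varepsilon&\text{if $n'$ is not a joint.}
\end{cases}$$
Let $\mathrm{out}(n')$ be the reverse of $\mathrm{in}(n')$ with every letter mirrored. The word $\varphi(\rho')$ consists of $\mathrm{or}(\rho')$, preceded by $\mathrm{out}(n')$ if the source of $\rho'$ is ${\uparrow}n'$, and followed by $\mathrm{in}(m')$ if the target is ${\downarrow}m'$. Its length is at most $9$. We extend $\varphi$ to words.

**Lemma 8.** *If $p\cdot w$ is defined in $M(t')$, then $h(p)\cdot\varphi(w)=h(p\cdot w)$ in $M(t)$.*

*Proof.* It suffices to show $h(\ell_{\rho'})\cdot\varphi(\rho')=h(r_{\rho'})$ for each rule $\rho'$.

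For a joint $n'$, let $\mathrm{top}(n')$ be $a$ if $n'$ is the root of the contractum, and otherwise let it be $o$, where $n'=(o,d)$. This node has the same level as $n'$. For $q={\updownarrow}n'(q_1,\dots,q_j)$, put $\hat h(q)={\updownarrow}\mathrm{top}(n')(h(q_1),\dots,h(q_j))$ if $n'$ is a joint, and $\hat h(q)=h(q)$ otherwise. Consider the computations
$$\begin{aligned}
{\downarrow}a(L,T)&\to{\downarrow}b(L,\bullet T)\to{\downarrow}c(L,T),\\
{\downarrow}o(B,L,T)&\to{\uparrow}b(L,o(B)::T)\to{\downarrow}d(o(B),L,T).
\end{aligned}$$
They show $\hat h(q)\cdot\mathrm{in}(n')=h(q)$ if $q$ starts with ${\downarrow}n'$. Their mirrors show $h(q)\cdot\mathrm{out}(n')=\hat h(q)$ if $q$ starts with ${\uparrow}n'$.

Now translate a side of $\rho'$ by $\hat h$ if it is an upward source or a downward target, and by $h$ otherwise. By Lemma 7(2), $\hat h$ is used only at children of the site. It remains to show that the translated rule is an instance of $\mathrm{or}(\rho')$. By symmetry we may assume that $\rho'$ is not a mirror. There are three cases.

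- *The site lies in the copy at $o$.* Its children are not joints. On both sides, the arguments of the control symbol before the last one end with the same lists $B,L$. The translation renames nodes and replaces $B$ by $o(B)$ on both sides.
- *The site lies in no copy, and $\rho'$ is not of the form $\mathsf{var}_{(o,y)}$.* The translation only renames nodes. It sends each child of the site to the corresponding child of the origin of the site.
- *The rule is $\mathsf{var}_{(o,y)}$, and its site $n$ lies in no copy.* The translated rule is
$${\downarrow}y(E,o(B),L_1,L_2,T)\to{\uparrow}n\big(L_2,\;y(E,o(B),L_1)::T\big),$$
which is an instance of $\mathsf{var}_y$. ∎

**Lemma 9.** *Let $t=\lambda z.s$ be a test. The run of $M(t)$ is finite. Its last state has the form ${\uparrow}\mathrm{root}(\bullet(\tau::\epsilon))$ if $s$ reduces to $\mathsf{true}$, and ${\uparrow}\mathrm{root}(\bullet\bullet(\tau::\epsilon))$ if $s$ reduces to $\mathsf{false}$. For every step $t\to t'$, we have $W(t)=\varphi(W(t'))$.*

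*Proof.* For $\lambda z.\mathsf{true}$ and $\lambda z.\mathsf{false}$, the runs have five and six steps and end as claimed.

Suppose that $t\to t'$ and that the run of $M(t')$ ends as claimed. The map $h$ preserves the initial state and the two shapes of last states, and no rule applies to the latter. By Lemma 8 and determinism, $W(t)=\varphi(W(t'))$ and the run of $M(t)$ ends as claimed.

Induction along a normalising reduction proves the claims about the run for all tests. Since every reduct of a test is a test, the equation holds for every step. ∎

### 3.3 Traces are Square-Free

The next theorem is a version of the square-freeness of regular paths in the work of Danos and Regnier [DR93, DR95]. We include a proof for our machine.

**Theorem 10.** *The trace of every test is square-free.*

*Proof.* Suppose otherwise. Choose a test $t$ and a factor $ww$ of $W(t)$ with $w$ nonempty and as short as possible among all tests. We find a reduct of $t$ whose trace has a shorter square.

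*Choosing the redex.* Say that $w$ *meets* a node $m$ if ${\downarrow}m$ or ${\uparrow}m$ is the source or target of one of its letters. Since $ww$ occurs in a run, each such symbol is both a source and a target in $w$. By Lemma 7(2), $w$ then has a letter whose site is the parent of $m$. It also has a letter whose site is $m$, or the binder of $m$ if $m$ is a variable.

Let $n$ be a site of minimal depth among the letters of $w$. Then $w$ does not meet $n$, so $n$ is an application by Lemma 7(3). Applying Lemma 7(2,3) repeatedly, we see that $w$ meets $n0,n00,\dots$, down to the first node $b$ that is not an application.

If $b$ were a variable, its binder would be a site of $w$ strictly above $n$. So $b$ is an abstraction, and its parent $a$ is a redex $(\lambda x.u)v$. All nodes on the path from $n$ to $a$ are applications, so:

> (∗) $w$ has a letter with site $b$, and no letter whose site is an abstraction above $a$.

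Contract this redex to obtain $t'$. By Lemma 9, $W(t)=\varphi(W(t'))$.

*Lifting the square.* Call letters with site $a$ or $b$ *auxiliary*. Every other letter of $W(t)$ is the origin of the corresponding letter of $W(t')$, which we call its *lift*. The two copies of $w$ therefore lift to adjacent factors $w_1,w_2$ of $W(t')$ of equal length.

By (∗), $|w_1|<|w|$. A maximal auxiliary factor of $W(t)$ is a single word $\mathrm{in}(n')$ or $\mathrm{out}(n')$, and these words have no repeated letter. So $ww$ is not entirely auxiliary, and $|w_1|>0$. It remains to show that $w$ determines the lifts of its letters, for then $w_1=w_2$.

Call a letter *inner* if its site is in $v$. By (∗), a letter of $w$ that is neither auxiliary nor inner has its index outside $v$. It therefore has only one possible lift.

Let $w_0$ be a maximal factor of inner letters in $w$. The lifts of its letters are consecutive in $W(t')$, so they lie in a single copy of $v$, say the one at $o$. We must recover $o$ from $w$. A letter of $w$ just before $w_0$ has its target in $v$ and its site outside $v$. By Lemma 7(2) and (∗), it is $\mathsf{arg}_a$. By the definition of $\varphi$, the letter before it in $W(t)$ is $\mathsf{var}_o$. Symmetrically, a letter of $w$ just after $w_0$ is $\overline{\mathsf{arg}}_a$, and the next letter of $W(t)$ is $\overline{\mathsf{var}}_o$.

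Thus $w$ determines $o$ if it has at least two letters on one side of $w_0$. This must be the case, since otherwise $w$ would have no letter with site $b$. ∎

### 3.4 Short Reductions Give Small Certificates

**Definition 11.** Let $M$ be a tree machine with finite trace $W$. A *certificate of size $g$* for $M$ consists of a grammar and a pattern $p_X$ for each symbol $X$ of the grammar, subject to three conditions.

1. The grammar is acyclic, has one production per nonterminal, and derives $W$ from its start symbol $S$. Its right-hand sides are nonempty and have total length at most $g$.
2. Every $p_X$ has at most $g$ holes. Moreover, $p_S=\sigma_0$, and $p_\rho=\ell_\rho$ for each terminal $\rho$.
3. For every production $A\to X_1\dots X_m$ and every $j\le m$, the pattern $p_A\cdot\mathrm{val}(X_1\dots X_{j-1})$ is defined and is an instance of $p_{X_j}$.

The size of the patterns is not restricted.

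**Theorem 12.** *If a test $t$ has a normalising reduction of length $k$, then $M(t)$ has a certificate of size $O((k+1)^2)$.*

*Proof.* Let the reduction be $t=t_0\to\dots\to t_k$. Let $h_i$ and $\varphi_i$ be the translations from $M(t_i)$ to $M(t_{i-1})$. Let $V_i$ be the set of nodes named by control symbols in the run of $M(t_i)$. The set $V_k$ has at most four nodes, all of level $0$.

Consider the step $t_{i-1}\to t_i$. By Lemma 9 and the computations in Lemma 8,
$$V_{i-1}\subseteq \mathrm{or}(V_i)\cup\{a,b\}\cup\{o:(o,d)\in V_i\}.$$
If the last set has $j\ge1$ elements, then $j$ nodes of $V_i$ have the same origin $d$, so $|\mathrm{or}(V_i)|\le|V_i|-j+1$. In all cases,
$$|V_{i-1}|\le|V_i|+3.$$
Passing from a node to its origin raises the level by at most one. Each of the nodes $a$, $b$ and $o$ is visited only on account of a joint in $V_i$ whose level is at least its own. Hence every $V_i$ has at most $3k+4$ nodes, all of level at most $k$.

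A rule occurring in $W(t_i)$ is determined by its kind and one node of $V_i$. So at most $8(3k+4)$ different rules occur in $W(t_i)$, and each has at most $k+1$ variables.

Take a symbol $(i,\rho)$ for each rule $\rho$ occurring in $W(t_i)$, and identify $(0,\rho)$ with the terminal $\rho$. The productions are
$$\begin{array}{rcll}
(i,\rho)&\to&(i-1,\rho_1)\dots(i-1,\rho_m)&\text{for }i\ge1\text{ and }\varphi_i(\rho)=\rho_1\dots\rho_m,\\
S&\to&(k,\rho_1)\dots(k,\rho_m)&\text{for }W(t_k)=\rho_1\dots\rho_m.
\end{array}$$
By Lemma 9 this grammar derives $W(t)$. Its right-hand sides have total length at most $6+72k(3k+4)$.

Put $H_i=h_1\circ\dots\circ h_i$ and $p_{(i,\rho)}=H_i(\ell_\rho)$. This pattern has at most $k+1$ holes. To check condition 3 for $(i,\rho)$, let $q_j=h_i(\ell_\rho)\cdot\rho_1\dots\rho_{j-1}$. By Lemma 8, $q_j$ is defined and is an instance of $\ell_{\rho_j}$. Applying Lemma 8 another $i-1$ times gives
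$$p_{(i,\rho)}\cdot\mathrm{val}\big((i-1,\rho_1)\dots(i-1,\rho_{j-1})\big)=H_{i-1}(q_j),$$
which is an instance of $H_{i-1}(\ell_{\rho_j})=p_{(i-1,\rho_j)}$. The same argument applies to $S$, because $H_k$ maps the initial state of $M(t_k)$ to that of $M(t)$. ∎

## 4 Simulating the λ-Calculus with Turing Machines

In Sections 4.1–4.4, $M$ is any tree machine whose trace $W$ is finite and square-free and which has a certificate of size $g$. The algorithms receive $M$ and $g$, but not the certificate. The hypotheses are needed only to show that the procedures succeed quickly. Any answer they return is correct for every value of $g$.

### 4.1 Templates

Consider an occurrence $[i,j)$ of a nonempty factor of $W$. Take the lowest node in the derivation tree of the certificate whose span contains $[i,j)$. If this node has label $X$ and its span starts at $i_0$, the *template* of the occurrence is $p_X\cdot W[i_0,i)$.

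**Lemma 13.** *Let $p$ be the template of $[i,j)$.*

1. *The pattern $p$ has at most $g$ holes, $\sigma_i$ is an instance of $p$, and $p\cdot W[i,j)$ is defined.*
2. *If $[i',j')\subseteq[i,j)$ is nonempty, then $p\cdot W[i,i')$ is an instance of the template of $[i',j')$.*
3. *The occurrences of any one word have at most $g$ different templates.*

*Moreover, one can mark at most $g$ positions of $W$ so that the first occurrence of every nonempty factor contains a mark.*

*Proof.* By condition 3 and induction, $p_X\cdot\mathrm{val}(X)$ is defined for every symbol $X$. Take a node with label $X$ starting at $i_0$, and a descendant with label $X'$ starting at $i_0'$. Induction along the path between them shows that $p_X\cdot W[i_0,i_0')$ is an instance of $p_{X'}$. This gives part 2. Applied to the root, it gives the instance claim of part 1. The bound on holes follows because rules preserve variables.

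For part 3, a single letter $\rho$ has only the template $\ell_\rho$. The template of a longer occurrence is determined by the label $A$ of its lowest node and its offset in $\mathrm{val}(A)$. The occurrence crosses a boundary between two adjacent symbols in the production of $A$. There are fewer than $g$ such boundaries in the grammar. Two occurrences of one word that cross the same boundary at different offsets would overlap, contradicting square-freeness.

For the marks, take the leftmost node with each nonterminal label, and mark the first position of each of its children. Consider the lowest nonterminal node containing the first occurrence of a factor. It is the leftmost node with its label, as otherwise there would be an earlier occurrence. The occurrence is a terminal child of this node or crosses a boundary between two children. In both cases it contains a mark. ∎

### 4.2 Following a Subtree

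Fix an SLP with $m$ nonterminals over the rules of $M$. Call a pair $(X,\alpha)$ *covered* if some occurrence of $\mathrm{val}(X)$ in $W$ has a template with a hole $\le\alpha$.

**Lemma 14.** *There is a procedure, running in time polynomial in $|M|$, $g$, $m$ and the size of a compressed address $\alpha$, that either fails or returns the port $\pi\le\alpha$ of $\mathrm{val}(X)$ and its image under $[\mathrm{val}(X)]$. It does not fail if $(X,\alpha)$ is covered.*

*Proof.* Keep a table of results for each nonterminal, initially empty. The call $\mathrm{Port}(X,\alpha)$ proceeds as follows.

1. If the table of $X$ contains a pair $(\pi,\pi')$ with $\pi\le\alpha$, return it.
2. If $X:=\rho$, find the hole $\pi\le\alpha$ of $\ell_\rho$. The result is $(\pi,[\rho](\pi))$. If there is no such hole, the whole procedure fails.
3. If $X:=YZ$, compute $(\pi_1,\pi_1')=\mathrm{Port}(Y,\alpha)$ and write $\alpha=\pi_1\gamma$. Then compute $(\pi_2,\pi_2')=\mathrm{Port}(Z,\pi_1'\gamma)$. The addresses $\pi_1'$ and $\pi_2$ are comparable. If $\pi_2=\pi_1'\delta$, the result is $(\pi_1\delta,\pi_2')$. Otherwise $\pi_1'=\pi_2\delta$, and the result is $(\pi_1,\pi_2'\delta)$.

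New results are entered in the table. The procedure also fails if it makes more than $2mg^2+1$ calls.

A prefix of $\alpha$ lies in $\operatorname{dom}[\mathrm{val}(YZ)]$ exactly if it has the form $\pi_1\gamma'$ with $\pi_2\le\pi_1'\gamma'$. So the results are correct. Each call adds $O(|M|)$ definitions to a composition system for the addresses. The time bound follows from Fact 5.

Now let $(X,\alpha)$ be covered by a template $p$ with a hole $\pi_0\le\alpha$. By Lemmas 13(1) and 4(2), $\pi_0\in\operatorname{dom}[\mathrm{val}(X)]$. So step 2 cannot fail on this call, and the port sought is a prefix of $\pi_0$.

If $X:=YZ$, both recursive calls are covered. Indeed, by Lemma 13(2), $p$ and $p\cdot\mathrm{val}(Y)$ are instances of the templates of the corresponding occurrences of $\mathrm{val}(Y)$ and $\mathrm{val}(Z)$. The first has the hole $\pi_0\le\alpha$, and the second has the hole $[\mathrm{val}(Y)](\pi_0)\le\pi_1'\gamma$. Each hole of an instance extends a hole of the more general pattern.

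Consequently all calls are covered, and every port in the table of a nonterminal is a prefix of a hole of one of its templates. There are at most $g^2$ such holes by Lemma 13, and each has at most one port as a prefix. Every call not answered in step 1 adds a new port. So there are at most $mg^2$ such calls, and at most $2mg^2+1$ calls in total. ∎

### 4.3 Executing a Compressed Word

**Lemma 15.** *Suppose we are given a composition system containing the state $\sigma_i$, and an SLP with $m$ nonterminals for a word $w$. In time polynomial in $|M|$, $g$ and the size of these inputs, one can compute the largest $j$ such that $W[i,i+j)$ is a prefix of $w$, together with $\sigma_{i+j}$. The number of definitions added to the composition system is polynomial in $|M|$, $g$ and $m$ alone.*

*Proof.* A *record* for a nonterminal $X$ is a pair of states $(e,e')$ with $e\cdot\mathrm{val}(X)=e'$.

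*Adapting a record.* Given a record and a state $\sigma$, we try to compute $\sigma\cdot\mathrm{val}(X)$. Working on a copy of the record, repeat the following at most $g$ times, as long as $e\ne\sigma$.

1. Find an address $\alpha$ at which $e$ and $\sigma$ have different symbols, by Lemma 6.
2. Compute the port $\pi\le\alpha$ and its image $\pi'$, by Lemma 14. Give up if this fails.
3. Replace $(e,e')$ by $\big(e[\pi\leftarrow\sigma|_\pi],\ e'[\pi'\leftarrow\sigma|_\pi]\big)$.

If we reach $e=\sigma$, return $e'$. Otherwise give up. By Lemma 4(3), the pair remains a record throughout, so a returned state is correct.

We claim that adaptation succeeds if $e$ and $\sigma$ are instances of the same template $p$ of $\mathrm{val}(X)$. In that case $\alpha$ extends a hole $\pi_0$ of $p$. So $(X,\alpha)$ is covered, and $\pi\le\pi_0$. After step 3, $e$ is still an instance of $p$, because $\pi$ is an address of $p$ and no variable occurs twice in $p$. The new $e$ agrees with $\sigma$ at $\pi_0$ and at all holes where it agreed before. As $p$ has at most $g$ holes, $g$ rounds suffice.

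*Execution.* Start without records, and call $\mathrm{Exec}(X,\sigma_i)$ on the start symbol $X$ of the SLP. A binary counter tracks the number of rules executed. The call $\mathrm{Exec}(X,\sigma)$ proceeds as follows.

- If $X:=\rho$, return $\sigma\cdot\rho$. If this is undefined, stop the whole procedure and report $\sigma$ and the counter.
- If $X:=YZ$, try to adapt each record of $X$ to $\sigma$, and return the result if one attempt succeeds. Otherwise compute $\sigma'=\mathrm{Exec}(Z,\mathrm{Exec}(Y,\sigma))$, store the record $(\sigma,\sigma')$, and return $\sigma'$.

Every call receives the state of the run at the current time, so the answer is correct.

When a record is stored for $X$, it belongs to an actual occurrence of $\mathrm{val}(X)$ in $W$. By the claim and Lemma 13(1), the template of this occurrence differs from the templates of all earlier records for $X$. By Lemma 13(3), each nonterminal gets at most $g$ records.

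Hence at most $mg$ calls recurse and return. At most $m$ further calls recurse and are interrupted when the procedure stops. Each call makes at most $g$ attempts of at most $g$ rounds, and each round adds $O(1)$ definitions of states. Each direct application of a rule adds $O(|M|)$ definitions. The compressed addresses are discarded after each round. Both bounds follow. ∎

### 4.4 Reconstructing the Trace

**Theorem 16.** *The last state of the run of $M$ can be computed, in compressed form, in time polynomial in $|M|$ and $g$.*

*Proof.* We maintain positions $q\le i$, initially $0$, a composition system for $W[0,i)$, and a separate one for $\sigma_i$. We call $W[q,i)$ the current *phrase*. Each round does the following.

1. If no rule applies to $\sigma_i$, output it. Otherwise apply the rule and increment $i$.
2. If $x=W[q,i)$ does not occur in $W[0,q)$, *close* the phrase by setting $q:=i$, and end the round.
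3. Otherwise let $j$ be the position of the first occurrence of $x$. Apply Lemma 15 to the prediction $W[j+|x|,q)$, and advance $i$ by the length of its valid prefix.

*At most $g$ phrases are closed.* A closed phrase $W[q,i)$ does not occur in $W[0,q)$. Any earlier occurrence would therefore overlap it, which is impossible. So it is a first occurrence and contains a mark. Closed phrases are disjoint, and there are at most $g$ marks.

*Step 3 is executed at most $g$ times per phrase.* Consider two successive executions within one phrase, with words $x,x'$ and positions $j,j'$. Since $x$ is a prefix of $x'$, we have $j\le j'$. The first execution followed the occurrence at $j$ until a mismatch or until the end of $W[0,q)$, and step 1 then added another letter. So $j\ne j'$.

The word $x$ occurs at both $j$ and $j'$, so square-freeness gives $j'\ge j+|x|$. The occurrences found during one phrase are thus pairwise disjoint. Each is a first occurrence in $W$ and contains a mark.

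It follows that there are $O(g^2)$ rounds. Each adds $O(1)$ definitions to the system for the trace. By Fact 5, every prediction therefore has an SLP of size polynomial in $g$. By the last claim of Lemma 15, the system of states also remains of polynomial size. Hence every round takes polynomial time. ∎

### 4.5 Computing Normal Forms

**Corollary 17.** *There is a Turing machine that, given a closed term $s$ reducing to $\mathsf{true}$ or $\mathsf{false}$, determines which in time polynomial in $|s|$ and $\mathrm{Time}(s)$.*

*Proof.* For $g=1,2,\dots$, run the algorithm of Theorem 16 on $M(\lambda z.s)$, and abort it when it exceeds its polynomial time bound. Any output is the last state of the run, and by Lemma 9 its first symbols give the answer. By Theorems 10 and 12, some $g\in O((\mathrm{Time}(s)+1)^2)$ succeeds. ∎

To compute arbitrary normal forms, we make their syntax observable. The translation follows Mogensen's self-reducer [Mog92].

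*Proof of Theorem 2.* Define three constructors and an application combinator:
$$\mathsf F(f)=\lambda lav.\,l\,f,\qquad \mathsf A(m,n)=\lambda lav.\,a\,m\,n,\qquad \mathsf V(b)=\lambda lav.\,v\,b,$$
$$D=\lambda mn.\ m\ (\lambda f.\,f\,n)\ (\lambda m'n'.\,\mathsf A(m,n))\ (\lambda b.\,\mathsf A(m,n)).$$
Translate terms by
$$x^\dagger=x,\qquad(\lambda x.u)^\dagger=\mathsf F(\lambda x.u^\dagger),\qquad(uv)^\dagger=D\,u^\dagger v^\dagger.$$
The translation has linear size and commutes with substitution. Also, $((\lambda x.u)v)^\dagger$ reduces to $(u[x:=v])^\dagger$ in seven steps. Hence $s^\dagger$ reduces to $t^\dagger$ in $7\,\mathrm{Time}(s)$ steps.

Let $u$ be normal, and let $\theta$ map its free variables to $\mathsf V(\mathsf{true})$ or $\mathsf V(\mathsf{false})$. Then $u^\dagger\theta$ reduces in at most $7|u|$ steps to the term $\langle u\rangle_\theta$ given by
$$\langle x\rangle_\theta=\theta(x),\qquad\langle\lambda x.u\rangle_\theta=\mathsf F(\lambda x.u^\dagger\theta),\qquad\langle u_1u_2\rangle_\theta=\mathsf A(\langle u_1\rangle_\theta,\,u_2^\dagger\theta).$$
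This follows by induction. In the last case $u_1$ is not an abstraction, so $\langle u_1\rangle_\theta$ is built with $\mathsf A$ or $\mathsf V$.

The three *selectors*
$$\lambda z.\,z\,(\lambda f.\,f\,\mathsf V(b))\,I\,I,\qquad\lambda z.\,z\,I\,(\lambda mn.\,m)\,I,\qquad\lambda z.\,z\,I\,(\lambda mn.\,n)\,I$$
pass in $O(1)$ steps to the body, the function and the argument, respectively. The first also tags the bound variable with a chosen Boolean $b$. For Booleans $b_1,b_2,b_3$, the term $\lambda z.\,z\,(\lambda f.b_1)(\lambda mn.b_2)(\lambda b.b_3)$ tests the constructor. The term $\lambda z.\,z\,I\,I\,I$ reads the tag of a variable.

We now construct $t$ from the root downwards. To examine a node, apply to $s^\dagger$ the selectors along its path, followed by a constructor test. To see whether a variable is bound by a given abstraction on its path, tag that abstraction with $\mathsf{true}$ and the others with $\mathsf{false}$, and read the tag.

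This requires $O(|t|^2)$ queries. Each is a closed term of size $O(|s|+|t|)$ that reduces to a Boolean in $7\,\mathrm{Time}(s)+O(|t|^2)$ steps. Corollary 17 answers all of them in polynomial time. ∎

### 4.6 The Combined Turing Machine

Given a term of size at most $m$ and one of its redexes, we can compute the reduct, or detect that its size exceeds $m$, in space $O(m)$ and time $\mathrm{poly}(m)$. To do so, write the reduct from left to right and stop if it becomes too long. Each index in it is computed from an input index and binder depths, which are found by rescanning the input.

**Theorem 18.** *For every tractable strategy there is a Turing machine with the following property. If the strategy normalises a closed term $s$ to $t$ by a reduction $R$, the machine computes $t$ from $s$ in time polynomial in $|s|$, $|t|$ and $\mathrm{Time}(R)$, and in space $O(\mathrm{Space}(R))$.*

*Proof.* For $m=|s|,2|s|,4|s|,\dots$, do the following, and halt as soon as a normal form is found.

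1. Run the machine of Theorem 2 on $s$ for $m$ steps.
2. Follow the strategy from $s$ for as long as all terms have size at most $m$.

One iteration takes space $O(m)$ and time $(\mathrm{Time}(R)+1)\cdot\mathrm{poly}(m)$. Let $N\ge|s|$ be the time bound of Theorem 2 on $s$. Step 1 succeeds once $m\ge N$, and step 2 succeeds once $m\ge\mathrm{Space}(R)$. So $m$ never exceeds $2\min(N,\mathrm{Space}(R))$. Both bounds follow, since $\mathrm{Time}(s)\le\mathrm{Time}(R)$. ∎

Without a tractable strategy, we obtain the space bound from confluence.

**Theorem 19.** *There is a Turing machine that computes the normal form of a closed normalising term $s$ in space $O(\mathrm{Space}(s))$.*

*Proof.* Let $G_m$ be the undirected graph whose vertices are the terms of size at most $m$ and whose edges are the β-steps between them. It has $2^{O(m)}$ vertices, and adjacency is decidable in space $O(m)$. Undirected connectivity is decidable in deterministic logarithmic space [Rei08], so connectivity in $G_m$ is decidable in space $O(m)$.

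For $m=|s|,|s|+1,\dots$, search for a normal term connected to $s$ in $G_m$. By confluence, any such term is the normal form of $s$. The search succeeds at the latest for $m=\mathrm{Space}(s)$. ∎

## 5 Simulating Turing Machines in the λ-Calculus

The converse simulation must work for every strategy. The encoding of [DA17] uses a fixed-point combinator, which some strong strategies unfold forever. We keep its Scott-encoded data, but pass the program as an argument and guard each instruction so that it cannot start early.

**Theorem 20.** *Let a Turing machine compute $f$ in time $\mathcal T$ and space $\mathcal S$. There is a closed term $s_f$ such that every maximal reduction of $s_f\ulcorner x\urcorner$ ends in $\ulcorner f(x)\urcorner$, has length $O(|x|+\mathcal T(|x|))$, and contains only terms of size $O(|x|+\mathcal S(|x|))$.*

*Proof.* Using two stacks per tape and block codes for the tape symbols, replace the Turing machine by a program with $\kappa$ stacks over $\Sigma=\{a_1,\dots,a_m\}$ and instructions $1,\dots,N$. The program executes $O(|x|+\mathcal T(|x|))$ instructions and stores $O(|x|+\mathcal S(|x|))$ letters. Stack 1 holds the input at the start and the output at the end. We may assume that the first instruction pops stack 1.

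Write $\vec y=y_1\dots y_\kappa$ and $\vec c=c_1\dots c_N$, and let $\vec y_{-i}$ be $\vec y$ without $y_i$. Instruction $q$ becomes a closed normal term $P_q$.

- For *halt*, put $P_q=\lambda\vec y\,\vec c\,z.\ y_1$.
- For *push $a_j$ on stack $i$ and go to $q'$*, put
$$P_q=\lambda\vec y\,\vec c\,z.\ z\ c_{q'}\ y_1\dots y_{i-1}\,(\lambda x_1\dots x_me.\,x_j\,y_i)\,y_{i+1}\dots y_\kappa\ \vec c\ I.$$
- For *pop stack $i$, and go to $q_j$ on reading $a_j$ or to $q_0$ if the stack is empty*, put
$$\begin{aligned}
P_q&=\lambda\vec y\,\vec c\,z.\ z\ y_i\ B_1\dots B_m\ B_0\ \vec y_{-i}\ \vec c\ I,\\
B_j&=\lambda y_i\,\vec y_{-i}\,\vec c\,z.\ z\ c_{q_j}\ \vec y\ \vec c\ I\qquad(1\le j\le m),\\
B_0&=\lambda\vec y_{-i}\,\vec c\,z.\ z\ c_{q_0}\ y_1\dots y_{i-1}\ulcorner\varepsilon\urcorner\, y_{i+1}\dots y_\kappa\ \vec c\ I.
\end{aligned}$$

A configuration $(q,w_1,\dots,w_\kappa)$ is represented by $P_q\ulcorner w_1\urcorner\dots\ulcorner w_\kappa\urcorner P_1\dots P_N\,I$.

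The variables $y_i$ and $c_q$ never occur in function position, so substituting closed normal terms for them creates no redex inside the body. The head redex is therefore the only redex until $z$ has been replaced by $I$. A halt instruction has then produced $\ulcorner w_1\urcorner$. Otherwise the only redex is the application of $I$ at the head. Contracting it gives the next configuration after a push, and a term $\ulcorner w_i\urcorner B_1\dots B_mB_0\cdots$ after a pop.

If $w_i$ is empty, $m+1$ forced steps select $B_0$. If $w_i=a_jw$, then $j$ forced steps create the inner redex $B_j\ulcorner w\urcorner$, whose contractum is normal. The remaining $m+1-j$ selection steps only discard closed normal arguments, and the inner redex can be contracted at any point among them. All orders reach the same term after the same number of steps. From there, as from $B_0$, the reduction to the next configuration is again forced.

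Every reduction thus passes through all successive configurations, with a bounded number of steps between them. No stack is ever duplicated, and all de Bruijn indices are bounded by a constant. The intermediate terms therefore have size $O(1+\sum_i|w_i|)$.

Finally, with the terms $B_j$ of the first instruction, put
$$s_f=\lambda y.\ y\ B_1\dots B_m\ B_0\ \ulcorner\varepsilon\urcorner\dots\ulcorner\varepsilon\urcorner\ P_1\dots P_N\ I,$$
with $\kappa-1$ copies of $\ulcorner\varepsilon\urcorner$. This term is normal, and the only step from $s_f\ulcorner x\urcorner$ starts the first pop. ∎

Every non-normal term in these reductions has a weak head redex whose argument is an abstraction. So weak call-by-name and weak call-by-value also carry out the entire simulation.

## 6 The Full λ-Calculus is Reasonable

*Proof of Theorem 3.* Suppose that $s_f$ computes $f$ in time $\mathcal T$ and space $\mathcal S$. On input $x$, build $s=s_f\ulcorner x\urcorner$, which has size $O(|x|+1)$. Its normal form $t=\ulcorner f(x)\urcorner$ has size $O(|f(x)|+1)$, and $f(x)$ can be read off $t$ in polynomial time and linear space. We have $\mathrm{Time}(s)\le\mathcal T(|x|)$ and $|t|\le\mathrm{Space}(s)\le\mathcal S(|x|)$.

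Since $\mathcal T,\mathcal S\in\Omega(n)$, Theorems 2 and 19 give the two machines of part 1. If the reductions follow a tractable strategy, Theorem 18 gives the machine of part 2. Part 3 is Theorem 20, where the summands $|x|$ are absorbed by $\mathcal T$ and $\mathcal S$. ∎

## 7 Related and Future Work

The closest earlier results are the theorem of Forster, Kunze and Roth [FKR20] and the polynomial simulation of leftmost-outermost reduction by Accattoli and Dal Lago [AD16]; see [Acc18] for a survey. For the task of computing an explicit normal form, Theorem 2 implies the polynomial bound for every particular strategy. It does not replace the low-degree bounds known for specific machines, nor the compact representations of large normal forms in [AD16]. Accattoli, Dal Lago and Vanoni [ADV24] give a machine-based measure that captures logarithmic space. The size of the largest term cannot do so, because it includes the input.

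Frandsen and Sturtivant [FS91] asked for implementations that are polynomial in a cost based on *parallel* β-steps. Asperti and Mairson [AM01] showed that the cost of such steps is not elementary. Theorem 2 shows that the best ordinary reduction, in contrast, does give a polynomial bound.

Several of our tools have precedents.

- Tracking paths through β-steps, as in Lemma 8, is classical in the geometry of interaction [ADLR94]. The choice of redex in Theorem 10 follows the special cuts of [DR95].
- The interaction abstract machine can be exponentially slow [ADV21]. Its jumping variants are polynomial in the number of weak head steps [CDV26], a number that can be exponential in $\mathrm{Time}(s)$.
- Accelerating a run by memoisation goes back to Cook [Coo71] and Gosper [Gos84]. It was applied to unary logic programs related to the geometry of interaction in [ABS15].
- The marks of Lemma 13 form a string attractor [KP18], and the phrase count is the usual comparison of Lempel–Ziv parsing with grammars [Ryt03].
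- Fici, Prezza and Venturini [FPV21] learn compressible strings with few prefix queries, in time polynomial in the uncompressed length. Theorem 16 must work in time polynomial in the compressed length, and must answer its own queries.

To our knowledge, the certificates of Theorem 12 and their use in Lemmas 14 and 15 are new.

We leave three questions open. The first is whether one machine can meet both bounds of Theorem 3(1) without a tractable strategy. The second is whether two terms can be tested for having the same normal form in time polynomial in their sizes and shortest reductions, when the normal forms are too large to write down. The third is how small the degree of the polynomial in Theorem 2 can be made; we have not tried to optimise it.
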